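\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rmk}[lem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\lra}[1]{\langle#1\rangle}
\newcommand{\bg}{\mathbf g}
\newcommand{\bp}{\boldsymbol\psi}
\newcommand{\bE}{\mathbf E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\allowdisplaybreaks

\begin{document}

\title{The critical velocity for kink--antikink collisions in perturbed sine-Gordon equations}
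\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study slow head-on collisions of a kink and an antikink for the equation $\phi_{tt}-\phi_{xx}+\sin\phi+\eps V'(\phi)=0$. We prove that there is a critical velocity $\nu_c\eps+o(\eps)$. The constant $\nu_c$ is explicit, and it is positive for generic $V$ and for the double sine-Gordon equation. Below the critical velocity the pair is captured: it collides arbitrarily many times and radiates the same energy, to leading order, at each collision. Above it the pair separates after one collision and keeps receding at least until time $e^{1/\eps}$. The proof uses the B\"acklund transform of the unperturbed equation, which turns the motion near the colliding pair into a forced Klein--Gordon equation near zero.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We consider real solutions on $\R\times\R$ of the scalar field equation
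\begin{equation}\label{eq}
\phi_{tt}-\phi_{xx}+W'(\phi)=0,\qquad W(\phi)=1-\cos\phi+\eps V(\phi).
\end{equation}
Here $\eps>0$ is small, and $V$ is a fixed smooth, even, $2\pi$-periodic function with $V(0)=V''(0)=0$. The condition on $V''(0)$ can always be arranged by rescaling. The choices $V=\pm(1-\cos\phi)^2$ give the \emph{double sine-Gordon equation}. Since $W'$ is Lipschitz, data in $H^1\times L^2$ produce global solutions, and these conserve the energy
\[
E=\tfrac12\int\phi_t^2\,dx+E_{\rm pot}(\phi),\qquad E_{\rm pot}(\phi)=\int\tfrac12\phi_x^2+W(\phi)\,dx .
\]

The \emph{kink} is the solution $H$ of $H'=\sqrt{2W(H)}$, $H(0)=\pi$. It increases from $0$ to $2\pi$, satisfies $H(-x)=2\pi-H(x)$, and has energy $M=\int (H')^2$. For $Y\in\R$ we define the even functions
\[
U(Y)=H(\cdot+Y)-H(\cdot-Y),\qquad Z(Y)=\partial_YU=H'(\cdot+Y)+H'(\cdot-Y).
\]
For large $|Y|$, the function $U(Y)$ is a kink and an antikink at distance $2|Y|$. They collide when $Y=0$.

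Suppose that the two approach each other with speed $v$. For $\eps=0$ they pass through each other and recover this speed. In nonintegrable models, numerical experiments show a \emph{critical velocity}. Faster pairs separate with a reduced speed, while slower pairs turn around and collide again. This has been known since the work on the $\phi^4$ model \cite{Su,CSW} and on the double sine-Gordon equation \cite{CPS}. We know of no proof of it for any scalar field equation.

We prove it for \eqref{eq}. There are two main statements.
\begin{enumerate}[(I)]
\item The motion of the pair on the time scale $1/\eps$ is determined through any number of collisions. It exhibits capture for $v<\nu_c\eps$ and escape for $v>\nu_c\eps$.
\item During one collision, the B\"acklund transform maps the remainder to a solution of the linear Klein--Gordon equation with a known source. This yields the value of $\nu_c$.
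\end{enumerate}

\subsection{Special explicit solutions}
For $\eps=0$ we write $U_0,Z_0$ for $U,Z$. The kink is $Q=4\arctan e^x$, $M=8$, and $U_0(Y)=4\arctan(\sinh Y/\cosh x)$. The function
\begin{equation}\label{f}
f(t,x)=4\arctan\frac{t}{\cosh x}=U_0(Y),\qquad \sinh Y=t,
\end{equation}
solves the sine-Gordon equation and has energy $16$. It describes a collision with zero asymptotic speed, and it separates the breathers from the unbound pairs. Thus the naive superposition $U_0$ is exact along $f$; see \cite{MORW} for this observation. We set
\begin{equation}\label{ab}
p_0=\sech Y,\quad \Delta=t^2+\cosh^2x,\quad \alpha=\tanh x\,\frac{t^2-\cosh^2x}{\Delta},\quad \beta=\frac{2t}{\Delta}.
\end{equation}
Through $t=\sinh Y$, we also regard $\Delta,\alpha,\beta$ as functions of $(Y,x)$.

\subsection{Complete integrability}
The B\"acklund transform of the sine-Gordon equation, with parameter $1$, is the system
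\begin{equation}\label{BT}
F_x-\tilde F_t=2\sin\tfrac F2\cos\tfrac{\tilde F}2,\qquad F_t-\tilde F_x=2\cos\tfrac F2\sin\tfrac{\tilde F}2 .
\end{equation}
It holds for $(F,\tilde F)=(Q,0)$ and for $(F,\tilde F)=(f,Q)$.

Koch and Yu \cite{KY} used the transform to deduce asymptotic stability of the kink from the decay of small solutions. At each time they treat it as an ordinary differential equation in $x$ with an exponentially decaying kernel, and they remove its free constant by an orthogonality condition. This moves estimates between a neighborhood of the soliton and a neighborhood of zero, uniformly in time. We apply the same idea to a nonintegrable equation and to two solitons in collision.

Earlier uses of the transform in stability problems include \cite{HW,MP,AMP}. In particular, \cite{MP} proves orbital stability of sine-Gordon $2$-solitons, and \cite{AMP} studies the linearized transform and its action on parities. For asymptotic stability of one kink, see also \cite{CLL,LS,CL,KMMV}.

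\subsection{Collisions in nonintegrable models}
Malomed \cite{Ma} computed the energy emitted in nearly integrable collisions by formal perturbation theory, and deduced thresholds for capture; see also the survey \cite{KM}. Goodman and Haberman \cite{GH} analyzed the critical velocity in a finite-dimensional model. For a related finite-dimensional model, a rigorous result is due to Gomide, Guardia and Seara \cite{GGS}.

For the field equation itself, the results known to us concern kinks that stay far apart. Chen and Jendrej \cite{CJ} constructed multi-kinks with distinct velocities. Jendrej, Kowalczyk and Lawrie \cite{JKL} classified pairs with zero asymptotic speed, and Jendrej and Lawrie \cite{JL} treated clusters. Moutinho \cite{Mo} showed that two slow $\phi^6$ kinks, which repel each other, rebound almost elastically. Inelastic collisions without capture were established for generalized KdV equations \cite{MM,Mu}, and a related result for the nonlinear Schr\"odinger equation is in \cite{Pe}.

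\subsection{Main results}
For $k\in\R$ put $\omega=\sqrt{1+k^2}$, and define
\begin{gather}
B(\xi)=\int_\R\frac{V'(4\arctan y)}{1+y^2}\,e^{-i\xi y}\,dy,\notag\\
\cR(k)=\frac1{\omega^3}\int_\R e^{ikx}\Big\{\omega^2\big[\xi(B-B'')+4B'\big]-4\xi B-2\xi^2B'\Big\}\Big|_{\xi=\omega\cosh x}dx,\label{R}\\
\kappa=\frac1{4\pi}\int_\R|\cR(k)|^2\,dk,\qquad \nu_c=\sqrt{\kappa/8}.\label{kappa}
\end{gather}

Fix $\nu\ge0$ and $A_0<0$, and set $\lambda_j=\nu^2-j\nu_c^2$. Let $A\in C^1([0,\infty))$ be the function with $A(0)=A_0$, $A'(0)=\sqrt{1+\nu^2A_0^2}$, and
\[
A''=\lambda_jA\quad\text{on }(\tau_j,\tau_{j+1}).
\]
Here $\tau_0=0$, the numbers $\tau_1<\tau_2<\cdots$ are the zeros of $A$, and $\tau_{j+1}=\infty$ if there is no further zero. On each piece we have $(A')^2=1+\lambda_jA^2$. If $\nu\ge\nu_c$, then $\tau_1$ is the only zero. If $\nu<\nu_c$, then $\tau_{j+1}-\tau_j=\pi/\sqrt{-\lambda_j}$ for all $j\ge1$, so $\tau_j\to\infty$.

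Below, $\phi=\phi^\eps$ is a family or a sequence of solutions, and all limits are taken as $\eps\to0$.

\begin{thm}\label{main}
{\rm(a) (Effective dynamics).} Let $\phi$ be solutions of \eqref{eq}, even in $x$, such that
\begin{equation}\label{data}
\begin{gathered}
\norm{(\phi,\phi_t)(0)-(U(Y_\eps),p_\eps Z(Y_\eps))}_{H^1\times L^2}=o(\eps),\\
\eps\sinh Y_\eps\to A_0,\qquad p_\eps/\eps\to\sqrt{\nu^2+A_0^{-2}}
\end{gathered}
\end{equation}
for some numbers $Y_\eps,p_\eps$. Fix $T>0$. For small $\eps$ there is a $C^1$ path $Y(t)$ on $[0,T/\eps]$ with
\begin{equation}\label{close}
\norm{\phi-U(Y)}_{H^1}+\norm{\phi_t-\dot YZ(Y)}_{L^2}\le C_T\,\eps,
\end{equation}
and the function $\tau\mapsto\eps\sinh Y(\tau/\eps)$ converges to $A$ in $C^1([0,T])$.

{\rm(b) (Capture).} Let $\nu<\nu_c$ and $n\ge2$. For small $\eps$ the pair collides at least $n$ times. If $t_1<\dots<t_n$ are the first zeros of $Y$, then for $1\le j<n$,
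\[
\eps(t_{j+1}-t_j)\to\frac{\pi}{\sqrt{j\nu_c^2-\nu^2}},\qquad
\max_{[t_j,t_{j+1}]}|Y|=\log\frac{2}{\eps\sqrt{j\nu_c^2-\nu^2}}+o(1).
\]

{\rm(c) (Escape).} Let $\nu>\nu_c$ and $\delta>0$. There is $T$ such that, for small $\eps$, the bound \eqref{close} persists until time $e^{1/\eps}$, and
\[
\dot Y(t)\ge\big(\sqrt{\nu^2-\nu_c^2}-\delta\big)\eps\qquad\text{for }T/\eps\le t\le e^{1/\eps}.
\]

{\rm(d) (Pairs arriving from infinity).} Let $v/\eps\to\nu>0$ and $\gamma=(1-v^2)^{-1/2}$, and put $\Phi=H(\gamma(x+vt))-H(\gamma(x-vt))$. Let $\phi$ be even solutions such that, for each fixed $\eps$ and every $N$,
\begin{equation}\label{pure}
\norm{(\phi-\Phi,\phi_t-\Phi_t)(t)}_{H^1\times L^2}=O(|t|^{-N})\qquad\text{as }t\to-\infty .
\end{equation}
Then \eqref{data} holds with $A_0=-1/2$ after a translation in time.

{\rm(e) (The constant).} For the double sine-Gordon equation,
\[
\nu_c^2=\frac{8\pi}{9}\int_\R\omega^2\Big(\int_\R\cos(kx)\,(1-\omega\cosh x)\,e^{-\omega\cosh x}\,dx\Big)^2dk>0.
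\]
More generally, $\nu_c>0$ for every $V$ outside a closed hyperplane.
\end{thm}

\begin{rmk}
Solutions satisfying \eqref{pure} are constructed in \cite{CJ}, with exponential convergence. For $\nu>\nu_c$, part (a) shows that the outgoing speed on the time scale $1/\eps$ is $\eps\sqrt{\nu^2-\nu_c^2}+o(\eps)$. The scaling $v_c\sim\eps$ is the prediction of the formal theory \cite{Ma,KM}. The quantity $\cR$ is a Melnikov integral of the type used for breathers in \cite{BMW,De}.
\end{rmk}

\begin{rmk}
The theorem has the following limitations. It concerns even solutions and small $\eps$, so it does not cover the $\phi^4$ model. Capture is proved for any fixed number of collisions, and escape for an exponentially long time. We do not determine the behavior as $t\to\infty$. We also do not resolve the range $|v-\nu_c\eps|=o(\eps)$, where resonance windows as in \cite{CPS} may occur.
\end{rmk}

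The next theorem isolates the role of the B\"acklund transform. Let $\bE$ be the space of even pairs in $H^1\times L^2$, let $\cE=\frac12\norm{\cdot}_{\bE}^2$, and let $G(t)$ be the isometric group on $\bE$ generated by $\psi_{tt}-\psi_{xx}+\psi=0$. An even solution close to the curve $U$ can be written as
\begin{equation}\label{dec}
\phi=U(Y)+g,\quad \phi_t=pZ(Y)+h,\qquad \lra{g,Z}=0,\quad \lra{h+\beta g,Z_0}=0 .
\end{equation}
We put $\bg=(g,h)$ and $\bp=\cT_Y\bg$, where $\cT_Y:\bE\to\bE$ is the linearized B\"acklund transform of Definition \ref{defT}.

\begin{thm}\label{coll}
There is $\Psi\in\bE$ with $\cE(\Psi)=\kappa$ and the following property. For every $K\ge1$ there are $C,\eta_0>0$ such that, if $0<\eta\le\eta_0$ and $\eps\ll_{K,\eta}1$, the following holds. Let $\phi$ be an even solution with $|E-2M|\le K\eps^2$. Assume that \eqref{dec} holds at a time $t_-$, with
\[
\sinh Y=-\eta/\eps,\qquad \norm{\bg}_{\bE}\le K\eps,\qquad |p-p_0|\le p_0/4 .
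\]
Then there are times $t_-<t_c<t_+$ with $Y(t_c)=0$ and $\sinh Y(t_+)=\eta/\eps$, such that
\begin{enumerate}[\rm i)]
\item on $[t_-,t_+]$ we have $\norm{\bg}_{\bE}+|\dot Y-p|\le C\eps$ and $|\frac d{dt}\sinh Y-1|\le C\eta^2$;
\item $\norm{G(t_c-t_+)\bp(t_+)-G(t_c-t_-)\bp(t_-)-\eps\Psi}_{\bE}\le C\eta\eps$.
\end{enumerate}
\end{thm}

\subsection{Ideas of the proofs}
The kinetic energy of the incoming pair is of order $\eps^2$. To decide between capture and escape, we must know the remainder up to $o(\eps)$, over a time of order $1/\eps$. The energy alone is not enough for this, because the potential in the linearized equation changes by a quantity of order one during the collision.

In Section \ref{secBT} we linearize \eqref{BT} along the chain $f\to Q\to0$. Even perturbations of $f$ become odd perturbations of $Q$, and these become even free waves. The parity is what keeps the kernels bounded uniformly in the distance between the kinks.

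In Section \ref{seccoll} we apply this map to \eqref{eq}. The errors are $O(\eps^2)$ per unit time, which is acceptable on an interval of length $\eta/\eps$. At the ends of that interval the kinks are already at distance about $2\log(1/\eps)$. From there on, a localized momentum in the spirit of \cite{JKL,JL} determines their motion with a relative error $O(1/\log(1/\eps))$.

Section \ref{secmain} joins the two regimes. There we also show that radiation from earlier collisions does not interfere with later ones. The momentum estimates are in Appendix \ref{appA}, and $\kappa$ is computed in Appendix \ref{appB}.

\section{Setup}

\subsection{Notations}
The symbols $\norm{\cdot}$ and $\lra{\cdot,\cdot}$ refer to $L^2(\R)$, and $\lra{Y}=\sqrt{1+Y^2}$. Implicit constants never depend on $\eps$ or $Y$. The symplectic form is
\[
\Omega((g,h),(g',h'))=\lra{h,g'}-\lra{g,h'}.
\]
We differentiate in time as if the data were smooth. The integrated identities extend to $H^1\times L^2$ by continuous dependence.

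A \emph{wave packet} is a solution $\chi$ of $\chi_{tt}-\chi_{xx}+\chi=0$ whose data have Fourier transforms in $C_c^\infty(\R\setminus\{0\})$. We split it as $\chi=\chi^++\chi^-$ according to the sign of the group velocity. By nonstationary phase there is $c>0$ such that, for $|t|\ge1$, the function $\chi^\pm$ and its derivatives are $O((|t|+|x|)^{-N})$ outside $\{\pm x/t\ge c\}$.

\subsection{Properties of the kinks}
Write $Z_Y=\partial_YZ$, use primes for derivatives of functions of $Y$, and define
\begin{gather*}
m=\norm{Z}^2,\qquad \cV=E_{\rm pot}(U),\qquad q=2(2M-\cV)/m,\\
N_0=W'(U)-U_{xx},\qquad \rho=-\big(N_0+qZ_Y+\tfrac12q'Z\big).
\end{gather*}
The equation $\dot Y=\sqrt q$ describes the motion along $U$ with energy $2M$. Along this motion, $U_{tt}-U_{xx}+W'(U)=-\rho$.

\begin{lem}\label{lemU}
The following hold uniformly in $Y$.
\begin{enumerate}[\rm a)]
\item $U-U_0$, $Z-Z_0$ and $Z_Y-\partial_YZ_0$ are $O(\eps)$ in $H^2$. Also $m\sim1$, $m=2M+O(\lra Ye^{-2|Y|})$ and $M=8+O(\eps)$.
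\item $\norm{N_0}+\norm{\partial_YN_0}\lesssim\lra Ye^{-2|Y|}$, $|\cV'|+|2M-\cV|\lesssim e^{-2|Y|}$, and $q=p_0^2(1+O(\eps))$. As $Y\to\infty$ and $\eps\to0$, we have $\cV'=(64+o(1))e^{-2Y}$.
\item $\rho=\eps\rho_1+O(\eps^2\lra Ye^{-2|Y|})$ in $L^2$. Here $\rho_1$ is independent of $\eps$, $\norm{\rho_1}\lesssim\lra Ye^{-2|Y|}$, and $\lra{\rho_1,Z_0}=0$.
\end{enumerate}
\end{lem}

\begin{proof}
In this proof $\eps$ may have either sign. Since $W''(0)=1$, the function $(2W(\phi))^{-1/2}-\phi^{-1}$ is smooth on $[0,\pi]$. Hence $H(x)$ is a smooth function of $(e^x,\eps)\in[0,1]\times(-\eps_0,\eps_0)$ that vanishes at $e^x=0$. By symmetry, all derivatives of $H$ in $(x,\eps)$ of positive order are $O(e^{-|x|})$. This gives a).

With $H_\pm=H(\pm x-Y)$ we have $U=2\pi-H_+-H_-$, so
\[
N_0=W'(H_+)+W'(H_-)-W'(H_++H_-).
\]
The right side vanishes when $H_+$ or $H_-$ lies in $2\pi\mathbb Z$. It is therefore a smooth multiple of $\sin(H_+/2)\sin(H_-/2)$. Thus $N_0$ and its derivatives in $(Y,\eps)$ are $O(e^{-2\max(|x|,|Y|)})$.

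We have $\cV'=\lra{N_0,Z}$ and $\cV(\pm\infty)=2M$. So $2M-\cV$, $q$ and their derivatives in $(Y,\eps)$ are $O(e^{-2|Y|})$. For $\eps=0$, the solution \eqref{f} shows that $q=p_0^2$, $\rho=0$ and $\cV=16-\frac12mp_0^2$. Taylor expansion in $\eps$ now gives b) and the bounds in c). Finally $\lra{\rho,Z}=-(\cV+\frac12mq)'=0$, which implies $\lra{\rho_1,Z_0}=0$.
\end{proof}

Since $m\sim1$ and $Z>0$, the implicit function theorem gives $\delta_0>0$ with the following property. If $\phi$ is even and $d=\norm{\phi-U(Y')}_{H^1}<\delta_0$ for some $Y'$, there is a unique $Y=Y'+O(d)$ such that $g=\phi-U(Y)$ is orthogonal to $Z(Y)$. Moreover $\norm g_{H^1}\lesssim d$. The last condition in \eqref{dec} then determines $p$ and $h$. Along a solution, $Y$ and $p$ are $C^1$. Replacing $\phi$ by $-\phi$ replaces $(Y,g)$ by $(-Y,-g)$.

\section{The B\"acklund transform}\label{secBT}

In this section $t=\sinh Y$. We write $L_Y=-\partial_x^2+\cos U_0(Y)$ and $L_Q=-\partial_x^2+\cos Q$. The generators of the linearized flows at $f$ and at $0$ are
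\[
\cL_Y(g,h)=(h,-L_Yg),\qquad \cL(\psi,\psi_1)=(\psi_1,\psi_{xx}-\psi).
\]

\subsection{Definitions}
Let $D=\partial_x+\alpha$ and $D^*=-\partial_x+\alpha$. Linearizing \eqref{BT} at $(f,Q)$ and at $(Q,0)$ gives, with $\sigma=\tanh x$,
\begin{align}
Dw&=u_t+\beta u,& w_t&=-D^*u+\beta w,\label{lin1}\\
\psi_t&=(\partial_x+\sigma)w,& w_t&=(\partial_x-\sigma)\psi.\label{lin2}
\end{align}
Since $f_t=p_0Z_0=4\cosh x/\Delta$, we have $\alpha=f_{tx}/f_t$ and $\beta=-f_{tt}/f_t$. Consequently
\begin{equation}\label{id1}
D^*Z_0=0,\qquad \partial_Y(p_0Z_0)=-\beta Z_0,\qquad \alpha_t=-\beta_x .
\end{equation}
The function $f_t$ solves $u_{tt}+L_Yu=0$, and $4/f_t=t^2\sech x+\cosh x$ solves $w_{tt}+L_Qw=0$. This gives
\begin{equation}\label{id2}
DD^*=L_Y+\beta^2-\beta_t,\qquad D^*D=L_Q+\beta^2+\beta_t .
\end{equation}
Note that $|\beta|\lesssim p_0$ and $|\beta_t|\lesssim p_0^2$, and that $\alpha,\partial_Y\alpha,\partial_Y\beta$ are bounded. Let $\Pi$ be the orthogonal projection onto $Z_0^\perp$.

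\begin{lem}\label{lemD}
The operator $D$ maps the odd functions in $H^1$ isomorphically onto the even functions in $L^2$ orthogonal to $Z_0$, with bounds uniform in $Y$. If $g\in H^1$ is even and $\lra{g,Z}=0$, then $\norm g_{H^1}\lesssim\norm{D^*g}$.
\end{lem}

\begin{proof}
We have $Z_0Dw=(Z_0w)_x$. So for even $r\perp Z_0$, the unique odd solution of $Dw=r$ is
\[
w(x)=\int_0^x\frac{Z_0(y)}{Z_0(x)}r(y)\,dy=-\int_x^\infty\frac{Z_0(y)}{Z_0(x)}r(y)\,dy .
\]
Note that $Z_0(x)\sim e^{-||x|-|Y||}$. We use the first formula for $0\le x\le|Y|$ and the second for $x\ge|Y|$. In both cases the kernel is $O(e^{-|x-y|})$. Young's inequality and the equation give $\norm w_{H^1}\lesssim\norm r$.

For the second claim, write $\Pi g=Dw$. Then $\norm{\Pi g}^2=\lra{w,D^*g}\lesssim\norm g\norm{D^*g}$. By Lemma \ref{lemU}, $\norm{g-\Pi g}\lesssim\eps\norm g$. Hence $\norm g\lesssim\norm{D^*g}$, and the bound on $g_x$ follows.
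\end{proof}

\begin{defn}\label{defT}
For $\bg=(g,h)\in\bE$ let $\ell_Y(\bg)=\lra{h+\beta g,Z_0}$. Let $w$ be the odd $H^1$ solution of $Dw=\Pi(h+\beta g)$, and put $w_1=-D^*g+\beta w$. We define $\cT_Y\bg=(\psi,\psi_1)$ by
\[
\psi(x)=-\cosh x\int_x^\infty w_1(y)\sech y\,dy,\qquad \psi_1=(\partial_x+\sigma)w .
\]
\end{defn}

Since $w_1$ is odd, $\psi$ is the unique even $H^1$ solution of $(\partial_x-\sigma)\psi=w_1$.

\subsection{A key proposition on $\cT_Y$}

\begin{prop}\label{propT}
The operators $\cT_Y$ and $\partial_Y\cT_Y$ are bounded on $\bE$ uniformly in $Y$, and $\cT_Y$ annihilates $(0,Z_0)$ and $(Z_0,p_0\partial_YZ_0)$. If $\ell_Y(\bg)=\ell_Y(\bg')=0$, then
\begin{enumerate}[\rm a)]
\item $\norm\bg_{\bE}\lesssim\norm{\cT_Y\bg}_{\bE}$, provided that $\lra{g,Z}=0$;
\item $2\cE(\cT_Y\bg)=\norm h^2+\lra{L_Yg,g}+O(p_0\norm\bg_{\bE}^2)$;
\item $\Omega(\cT_Y\bg,\cT_Y\bg')=\Omega(\bg,\bg')$;
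\item $p_0(\partial_Y\cT_Y)\bg+\cT_Y\cL_Y\bg=\cL\cT_Y\bg$, provided that $\bg\in H^2\times H^1$.
\end{enumerate}
\end{prop}

\begin{proof}
We have $w=(D^*D)^{-1}D^*(h+\beta g)$. By Lemma \ref{lemD}, the operator $D^*D$ is uniformly coercive on odd $H^1$ functions. So the map $\bg\mapsto(w,w_1)$ and its $Y$-derivative are uniformly bounded. The factorizations
\begin{equation}\label{fac}
(-\partial_x+\sigma)(\partial_x+\sigma)=L_Q,\qquad(\partial_x+\sigma)(-\partial_x+\sigma)=1-\partial_x^2
\end{equation}
give
\begin{equation}\label{iso}
2\cE(\cT_Y\bg)=\norm{w_1}^2+\lra{L_Qw,w}.
\end{equation}
This proves the bounds. For both of the stated vectors, \eqref{id1} gives $w=w_1=0$.

For a), the formula $w=\sech x\int_0^x\psi_1\cosh y\,dy$ gives $\norm w_{H^1}\lesssim\norm{\psi_1}$. We then use $D^*g=\beta w-w_1$, Lemma \ref{lemD}, and $h=Dw-\beta g$. Part b) follows from \eqref{iso} and \eqref{id2}. For c), we integrate by parts twice:
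\[
\Omega(\bg,\bg')=\lra{Dw,g'}-\lra{g,Dw'}=\lra{w_1,w'}-\lra{w,w_1'}=\lra{\psi_1,\psi'}-\lra{\psi,\psi_1'}.
\]

For d), let $u$ solve $u_{tt}+L_Yu=0$ with data $\bg$ at the given time. The quantity $p_0\ell_Y(u,u_t)=\Omega((u,u_t),(f_t,f_{tt}))$ is conserved, so it vanishes for all $t$. Thus $Dw=u_t+\beta u$ for all $t$. Differentiating, and using \eqref{id1} and \eqref{id2}, we get
\begin{equation}\label{Dwt}
D(w_t-w_1)=u_{tt}+L_Yu=0.
\end{equation}
Hence $w_t=w_1$. Next,
\begin{align*}
\partial_tw_1&=-D^*(Dw-\beta u)+\beta_xu+\beta_tw+\beta w_1\\
&=-D^*Dw+\beta(D^*u+w_1)+\beta_tw=-L_Qw .
\end{align*}
By \eqref{fac} we conclude that $\psi_t=\psi_1$ and $\partial_t\psi_1=\psi_{xx}-\psi$. This is d).
\end{proof}

\subsection{Solving the B\"acklund transform}
The inverse map has a closed form.

\begin{lem}\label{leme}
Let $\chi$ be an even wave packet, and put
\begin{equation}\label{e}
e=\chi_{tt}+\frac2\Delta\big(\cosh^2x\,\chi-\sinh x\cosh x\,\chi_x-t\chi_t\big).
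\end{equation}
Then $e_{tt}+L_Ye=0$, $\ell_Y(e,e_t)=0$, and $\cT_Y(e,e_t)=(\chi_{tt},\chi_{ttt})$.
\end{lem}

\begin{proof}
The functions $w=(\partial_x-\sigma)\chi_t$ and $\psi=\chi_{tt}$ satisfy \eqref{lin2}. Differentiating \eqref{e} gives
\[
(\Delta e)_t=\Delta\chi_{ttt}-2\sinh x\cosh x\,w,\qquad(\partial_x-\sigma)(\Delta e)=\Delta w_t-2tw .
\]
Since $\Delta_t=\beta\Delta$ and $\Delta_x=(\sigma-\alpha)\Delta$, these are the equations \eqref{lin1} with $u=e$. They give the last two claims. The first claim follows from the first equality in \eqref{Dwt}.
\end{proof}

\section{Proof of Theorem \ref{coll}}\label{seccoll}

From now on $t$ is the time variable of \eqref{eq}, and we write $s=\sinh Y$.

\subsection{The energy and the center}

\begin{lem}\label{lemE}
If $\norm\bg_{\bE}$ is small and $|p|\lesssim1$, then
\begin{equation}\label{Ydot}
|\dot Y-p|\lesssim(p_0+|p|+\eps)\norm\bg_{\bE},
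\end{equation}
and
\begin{equation}\label{Eexp}
\begin{split}
E-2M={}&\tfrac12m(p^2-q)+\cE(\bp)+O\big((p_0+\eps+\norm\bg_{\bE})\norm\bg_{\bE}^2\big)\\
&+O\big((p_0|p-p_0|+\eps p_0+\eps|p|)\norm\bg_{\bE}\big).
\end{split}
\end{equation}
In particular, if $|p|+\norm\bg_{\bE}+e^{-|Y|}\lesssim\eps$, then
\begin{equation}\label{bal}
E-2M=8\Lambda+\cE(\bp)+o(\eps^2),\qquad\text{where }\Lambda=\dot Y^2-4e^{-2|Y|}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{dec}, \eqref{id1} and Lemma \ref{lemU},
\begin{equation}\label{hZ}
\lra{h,Z}=-\lra{g,\beta Z_0}+O(\eps\norm h)=p_0\lra{g,Z_Y}+O(\eps\norm\bg_{\bE}).
\end{equation}
Differentiating $\lra{g,Z}=0$ gives $m(p-\dot Y)+\lra{h,Z}+\dot Y\lra{g,Z_Y}=0$. This proves \eqref{Ydot}.

By Taylor's formula,
\[
E=\cV+\tfrac12mp^2+\lra{N_0,g}+p\lra{Z,h}+\tfrac12\norm h^2+\tfrac12\lra{L_Yg,g}+O\big((\eps+\norm\bg_{\bE})\norm\bg_{\bE}^2\big).
\]
The definition of $\rho$ and Lemma \ref{lemU} give $\lra{N_0,g}=-p_0^2\lra{g,Z_Y}+O(\eps p_0\norm g)$. Together with \eqref{hZ} and Proposition \ref{propT} b), this proves \eqref{Eexp}. For \eqref{bal}, use also \eqref{Ydot}, $m=16+o(1)$ and $q=(4+o(1))e^{-2|Y|}$.
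\end{proof}

\subsection{The equation near zero}
Let $K_1$ be a large constant to be chosen. We work on an interval $[t_-,t^*]$ on which
\begin{equation}\label{boot}
|s|\le\eta/\eps,\qquad\norm\bg_{\bE}\le K_1\eps,\qquad|p-p_0|\le p_0/2 .
\end{equation}
There $p_0\ge\eps/(2\eta)$. In this subsection the implicit constants may depend on $K$ and $K_1$, but not on $\eta$.

By \eqref{Eexp}, $|p^2-q|\lesssim\eps^2+\eps p_0|p-p_0|$. Since $|q-p_0^2|\lesssim\eps p_0^2$ and $|p^2-p_0^2|\ge p_0|p-p_0|$, it follows that
\begin{equation}\label{pp}
|p-p_0|\lesssim\eps p_0+\eps^2/p_0\lesssim\eps,\qquad|p^2-q|\lesssim\eps^2 .
\end{equation}
By \eqref{Ydot} we have $|\dot Y-p|\lesssim\eps p_0$. Hence
\begin{equation}\label{sdot}
\dot s=\dot Y/p_0=1+O(\eps+\eps^2s^2)=1+O(\eps+\eta^2).
\end{equation}
For small $\eta$, we conclude that $t^*-t_-\le3\eta/\eps$ and that the last bound in \eqref{boot} improves.

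Substituting \eqref{dec} into \eqref{eq}, we obtain $\partial_t\bg=\cL_Y\bg+\mathbf F$ with
\[
\mathbf F=(p-\dot Y)(Z,pZ_Y)+\big(0,\ \rho+(\tfrac12q'-\dot p)Z+(q-p^2)Z_Y+N\big).
\]
Here $N=g\cos U_0-W'(U+g)+W'(U)$, so $\norm N\lesssim\eps^2$. Differentiating $\ell_Y(\bg)=0$ gives $\lra{h_t,Z_0}=O(\eps)$. Pairing the equation for $h$ with $Z_0$ then gives $|\frac12q'-\dot p|\lesssim\eps$.

By Lemma \ref{lemU} and \eqref{pp}, the vectors $(0,Z)$ and $(Z,pZ_Y)$ lie within $O(\eps)$ of the kernel of $\cT_Y$. Their coefficients in $\mathbf F$ are $O(\eps)$. Therefore
\[
\cT_Y\mathbf F=\eps\mathbf S(s)+O(\eps^2),\qquad\mathbf S(s):=\cT_Y(0,\rho_1(Y)).
\]
The function $\mathbf S$ does not depend on $\eps$, and $\norm{\mathbf S(s)}_{\bE}\lesssim\lra s^{-2}\log(2+|s|)$. Proposition \ref{propT} d) now yields
\begin{equation}\label{KG}
\partial_t\bp=\cL\bp+(\dot Y-p_0)(\partial_Y\cT_Y)\bg+\cT_Y\mathbf F=\cL\bp+\eps\mathbf S(s(t))+O(\eps^2)\quad\text{in }\bE.
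\end{equation}

\subsection{End of the proof}
We apply Duhamel's formula to \eqref{KG} and use Proposition \ref{propT} a). This gives
\[
\norm\bg_{\bE}\le C_0\Big(K+\int\norm{\mathbf S}_{\bE}\,ds+C(K,K_1)\eta\Big)\eps,
\]
where $C_0$ is independent of $K$ and $K_1$. Choose first $K_1$ and then $\eta_0$ so that the right side is at most $K_1\eps/2$. By continuity, \eqref{boot} holds until $s$ reaches $\eta/\eps$. This proves i).

Define
\begin{equation}\label{Psi}
\Psi=\int_\R G(-s)\mathbf S(s)\,ds .
\end{equation}
By \eqref{sdot}, for each fixed $s$ we have $t(s)-t_c\to s$ and $dt/ds\to1$ as $\eps\to0$, uniformly over the solutions considered. Dominated convergence gives
\[
\int_{t_-}^{t_+}G(t_c-t)\mathbf S(s(t))\,dt\to\Psi .
\]
The last term in \eqref{KG} contributes $O(\eta\eps)$, so ii) follows. The identity $\cE(\Psi)=\kappa$ is proved in Appendix \ref{appB}. \qed

\section{Proof of Theorem \ref{main}}\label{secmain}

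\subsection{The motion between collisions}
By \eqref{id2} and Lemma \ref{lemD}, we have $\lra{L_Yg,g}\gtrsim\norm g_{H^1}^2$ if $|Y|$ is large, $g$ is even and $g\perp Z$. After decreasing $\delta_0$, Taylor's formula and Lemma \ref{lemU} give, for large $|Y|$,
\begin{equation}\label{coer}
E_{\rm pot}(U(Y)+g)\ge2M-Ce^{-2|Y|}+c\norm g_{H^1}^2 .
\end{equation}

Fix a smooth, odd, nondecreasing function $\theta_0$ that equals $1$ on $[\frac12,\infty)$. For $Y>0$ put $\theta=\theta_0(x/Y)$, and define
\begin{gather*}
\cP=\int\phi_t(Z-\theta g_x)\,dx,\qquad\tilde\cP=\cP-\frac12\int\theta_xg\phi_t\,dx,\\
I=\int_{|x|\le Y/2}(\phi_t^2+g_x^2+g^2)\,dx .
\end{gather*}

\begin{prop}\label{out}
Let $K\ge1$ and $\eps\ll_K1$, and let $\phi$ be an even solution with $|E-2M|\le K\eps^2$. Assume that at some time \eqref{dec} holds with $\norm g_{H^1}$ small and $Y\ge\log(1/\eps)-K$. Then \eqref{dec} persists, forward and backward in time, as long as $Y\ge\log(1/\eps)-K$. During that time, with constants depending on $K$,
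\begin{gather}
\norm g_{H^1}+\norm{\phi_t}+|\dot Y|\lesssim\eps,\qquad|\cP-2M\dot Y|+|\tilde\cP-2M\dot Y|\lesssim\eps^2,\label{apriori}\\
\Big|\frac{d\cP}{dt}+\cV'(Y)\Big|\lesssim\frac IY+\eps^2e^{-Y/2},\label{Pdot}\\
\frac{d\tilde\cP}{dt}\ge-C\Big(e^{-2Y}+\frac{\eps^2}{Y^3}+\frac{\eps^4}Y\Big).\label{mono}
\end{gather}
\end{prop}

The proof is in Appendix \ref{appA}. For $Y<0$ we apply the proposition to $-\phi$. It has the following consequence.

\begin{lem}\label{lemode}
Let $|E-2M|\lesssim\eps^2$. Suppose that at times $t_\eps$ the decomposition \eqref{dec} holds with $g$ small, and that $\eps\sinh Y\to a\ne0$ and $\frac d{dt}\sinh Y\to a'$. Put $\lambda=((a')^2-1)/a^2$, and let $\tilde A$ solve $\tilde A''=\lambda\tilde A$ with data $(a,a')$ at $0$. On every compact interval that contains $0$ and no zero of $\tilde A$,
\[
\eps\sinh Y(t_\eps+\tau/\eps)\to\tilde A(\tau)\quad\text{in }C^1,\qquad\Lambda/\eps^2\to\lambda\quad\text{uniformly}.
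\]
\end{lem}

\begin{proof}
We may take $a>0$. Put $y=Y-\log(1/\eps)$ and $z=\cP/(2M\eps)$. While $y$ is bounded, \eqref{apriori}, \eqref{Pdot} and Lemma \ref{lemU} give
\[
\frac{dy}{d\tau}=z+o(1),\qquad\frac{dz}{d\tau}=-4e^{-2y}+o(1).
\]
By Gronwall's inequality, $y$ converges in $C^1$ to a solution of $y''=-4e^{-2y}$. For that solution $(y')^2-4e^{-2y}$ is constant and equal to $\lambda$, and $\tilde A=e^y/2$ solves $\tilde A''=\lambda\tilde A$.
\end{proof}

\subsection{The effective dynamics and capture}
By \eqref{data}, at $t=0$ we have $Y=Y_\eps+o(\eps)$, $p=p_\eps+o(\eps)$ and $\norm\bg_{\bE}=o(\eps)$. So \eqref{bal} gives
\begin{equation}\label{Etot}
E-2M=8\nu^2\eps^2+o(\eps^2).
\end{equation}
We prove by induction on $j$ that the conclusion of part (a) holds for all $T<\tau_{j+1}$. The case $j=0$ follows from Lemma \ref{lemode} and Proposition \ref{out}.

Assume the statement for some $j$ with $\tau_{j+1}<\infty$. Replacing $\phi$ by $-\phi$ if necessary, we may assume $A'(\tau_{j+1})=1$. Fix a small $\eta>0$. Let $t_-$ be the time near $\tau_{j+1}/\eps$ at which $\eps\sinh Y=-\eta$. At that time $\Lambda=(\lambda_j+o(1))\eps^2$ and $p/p_0=1+O(\eta^2)+o(1)$. By \eqref{bal} and \eqref{Etot},
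\begin{equation}\label{radin}
\cE(\bp(t_-))=j\kappa\eps^2+o(\eps^2).
\end{equation}
Therefore Theorem \ref{coll} applies, with $K$ independent of $\eta$.

The next lemma says that no radiation comes in to meet the collision.

\begin{lem}\label{weak}
We have $\eps^{-1}G(t_c-t_-)\bp(t_-)\rightharpoonup0$ weakly in $\bE$.
\end{lem}

\begin{proof}
The family is bounded. By density, it suffices to show that
\[
\Omega\big(\bp(t_-),(\chi_{tt},\chi_{ttt})(t_--t_c)\big)=o(\eps)
\]
for each even wave packet $\chi$. By Proposition \ref{propT} c) and Lemma \ref{leme}, this quantity equals $\Omega(\bg(t_-),\mathbf e)$. Here $\mathbf e=(e,e_t)$ is computed from \eqref{e}, with the coefficients taken at $Y(t_-)$ and the derivatives of $\chi$ taken at time $t_--t_c$.

Put $R=\eps^{-1/2}$, and call a quantity negligible if it is $O(\eps^N)$ for every $N$. For $0\le t\le t_-$ we have $t-t_c\le-\eta/(2\eps)$. So $\chi^\pm(t-t_c)$ is negligible on $\{\pm x\ge-R\}$. On $\{|x|\ge R\}$, formula \eqref{e} reduces to $\chi_{tt}+2\chi-2\sgn(x)\chi_x$, up to a negligible error. Hence $\mathbf e$ differs negligibly from $(\tilde\chi,\tilde\chi_t)(t_--t_c)$, where $\tilde\chi$ is the wave packet
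\[
\tilde\chi=\chi_{tt}+2\chi+2\partial_x(\chi^+-\chi^-).
\]

On $[0,t_-]$ we have $|Y|\lesssim\log(1/\eps)$, so $U$ and $Z$ are negligible on $\{|x|\ge R\}$. Thus
\[
J(t):=\Omega\big((\phi,\phi_t)(t),(\tilde\chi,\tilde\chi_t)(t-t_c)\big)
\]
differs negligibly from the same expression with $\bg$ in place of $(\phi,\phi_t)$. In particular $J(0)=o(\eps)$. Moreover
\[
\dot J=\lra{\phi-W'(\phi),\tilde\chi(t-t_c)}=O(\eps^3),
\]
because $W'(\phi)=\phi+O(\phi^3)$ and $\norm\phi_{H^1(|x|\ge R)}\lesssim\eps$. Since $t_-\lesssim1/\eps$, we obtain $J(t_-)=o(\eps)$.
\end{proof}

By part ii) of Theorem \ref{coll}, Lemma \ref{weak} and \eqref{radin},
\[
\cE(\bp(t_+))=\big((j+1)\kappa+O(\eta)+o(1)\big)\eps^2 .
\]
We use \eqref{bal} and \eqref{Etot} again, and find
\[
\Lambda(t_+)=\big(\lambda_{j+1}+O(\eta)+o(1)\big)\eps^2,\qquad\eps\sinh Y(t_+)=\eta,\qquad\dot Y(t_+)>0 .
\]
By part i) of Theorem \ref{coll}, $\eps t_\pm=\tau_{j+1}+O(\eta)$. On $[\eps t_-,\eps t_+]$, the function $\eps\sinh Y(\tau/\eps)$ is within $O(\eta)$ of $A$ in $C^1$.

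Let $T<\tau_{j+2}$. We apply Lemma \ref{lemode} at $t_+$, along subsequences for which the data converge. The limit $\tilde A$ is determined by parameters within $O(\eta)$ of those of $A$. So for small $\eta$ it does not vanish before time $T$, and
\[
\limsup_{\eps\to0}\norm{\eps\sinh Y(\cdot/\eps)-A}_{C^1([0,T])}\le C_T\,\eta .
\]
Letting $\eta\to0$ gives the convergence. The bound \eqref{close} follows from Theorem \ref{coll} and \eqref{apriori} for one fixed $\eta$. This completes the induction and proves part (a).

The zeros of $A$ are simple. If $\nu<\nu_c$, then $\max_{[\tau_j,\tau_{j+1}]}|A|=(-\lambda_j)^{-1/2}$ for $j\ge1$. So part (b) follows from part (a).

\subsection{The escape}
Let $\mu=\sqrt{\nu^2-\nu_c^2}$, and assume $\delta<\mu/2$. Choose $T>\tau_1$ with $A(T)\ge1$; we will take $T$ large. At $t_0=T/\eps$, part (a) gives
\[
\dot Y\ge(\mu-o(1))\eps,\qquad e^{-2Y}\lesssim\eps^2A(T)^{-2}.
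\]
Consider an interval $[t_0,t^*]$ with $t^*\le e^{1/\eps}$ on which $\dot Y\ge\mu\eps/2$. Proposition \ref{out} applies there with $K$ independent of $T$, and $\log Y\lesssim1/\eps$. We integrate \eqref{mono}, using $dt\lesssim\eps^{-1}dY$, and obtain
\[
\tilde\cP(t)-\tilde\cP(t_0)\ge-\frac C\eps\Big(e^{-2Y(t_0)}+\frac{\eps^2}{Y(t_0)^2}+\eps^3\Big)\ge-\big(CA(T)^{-2}+o(1)\big)\eps .
\]
For large $T$, this and \eqref{apriori} give $\dot Y\ge(\mu-\delta)\eps$. A continuity argument proves part (c).

\subsection{Pairs arriving from infinity}
We replace $\phi(t)$ by $-\phi(-t)$, so that \eqref{pure} holds as $t\to+\infty$. Then $E=2M\gamma$, which implies \eqref{Etot}. For large $t$, the function $\phi(t)$ is $O(\eps^2)$-close to $U(vt)$. So Proposition \ref{out} applies backward from $t=\infty$, as long as $Y\ge\log(1/\eps)$. Define
\[
\cD=E-v\cP-2M/\gamma=v(2M\gamma v-\cP).
\]
Since $\norm{Z+\theta U_x}\lesssim e^{-Y/2}$, we have
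\begin{equation}\label{Ptrue}
\cP=-\int\theta\phi_t\phi_x\,dx+O(\eps e^{-Y/2}).
\end{equation}
Thus \eqref{pure} gives $\cD=O(t^{-N})$ as $t\to\infty$, for every $N$.

We claim that
\begin{equation}\label{wall}
I\lesssim|\cD|+r(Y),\qquad r(Y):=e^{-2Y}+\eps^2e^{-Y/2}.
\end{equation}
Let $\hat\phi(x)=\phi(x/\gamma)$. Completing the square in \eqref{Ptrue} and using $|\theta|\le1$, we get
\[
E-v\cP\ge\tfrac12\norm{\phi_t+v\theta\phi_x}^2+\gamma^{-1}E_{\rm pot}(\hat\phi)-Cr(Y).
\]
The function $\hat\phi$ is $O(\eps)$-close to $U(\gamma Y)$. So $\hat\phi=U(\hat Y)+\hat g$, with $\hat g\perp Z(\hat Y)$ and $\hat Y=\gamma Y+O(\eps)$. By \eqref{coer},
\[
\norm{\phi_t+v\theta\phi_x}^2+\norm{\hat g}_{H^1}^2\lesssim|\cD|+r(Y).
\]
On $\{|x|\le Y/2\}$, the difference $g(x)-\hat g(\gamma x)=U(\hat Y)(\gamma x)-U(Y)(x)$ and its $x$-derivative are $O(\eps Ye^{|x|-Y})$. Also $|U_x|\lesssim e^{|x|-Y}$ there. This proves \eqref{wall}.

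By \eqref{Pdot} and \eqref{wall}, $|\dot\cD|\lesssim v(|\cD|/Y+r(Y))$. For large $t$ we have $\dot Y=v+O(\eps^2)$. Let $L$ be a large constant, and consider a half-line $[t^*,\infty)$ on which $\dot Y\ge v/2$ and $Y\ge\log(1/\eps)+L$. There $|d\cD/dY|\le C(|\cD|/Y+r(Y))$, and $Y^C\cD\to0$ at infinity. Hence
\[
|\cD|\lesssim\int_Y^\infty(y/Y)^Cr(y)\,dy\lesssim r(Y),\qquad\dot Y=\big(\nu+O_\nu(e^{-2L})+o(1)\big)\eps .
\]
For $L\gg_\nu1$ this improves the bound $\dot Y\ge v/2$. So the estimates hold back to the time when $Y=\log(1/\eps)+L$. At that time $\Lambda=(\nu^2+O_\nu(e^{-2L})+o(1))\eps^2$.

By Lemma \ref{lemode}, applied along subsequences, the same is true at the last time when $Y=\log(1/\eps)$, and $\dot Y>0$ then. That time does not depend on $L$. Letting $L\to\infty$, we get $\Lambda=\nu^2\eps^2+o(\eps^2)$ there. Now \eqref{bal}, \eqref{Etot} and Proposition \ref{propT} a) give $\norm\bg_{\bE}=o(\eps)$. Undoing the time reversal, we obtain \eqref{data} with $A_0=-1/2$. This proves part (d). Part (e) is proved in Appendix \ref{appB}. \qed

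\appendix

\section{Proof of Proposition \ref{out}}\label{appA}

By \eqref{coer} and conservation of energy, $\norm{\phi_t}^2+\norm g_{H^1}^2\lesssim\eps^2$. So the decomposition persists. Differentiating $\lra{g,Z}=0$ gives $\dot Y(m-\lra{g,Z_Y})=\lra{\phi_t,Z}$, and \eqref{apriori} follows.

Put
\[
N_1=W'(U+g)-W'(U),\quad N_2=N_1-W''(U)g,\quad\cN=W(U+g)-W(U)-W'(U)g .
\]
Then
\[
\phi_{tt}=g_{xx}-N_0-N_1,\qquad g_t=\phi_t-\dot YZ,\qquad\partial_x\cN=N_1g_x+N_2U_x .
\]
We also have $\partial_YN_0=W''(U)Z-Z_{xx}$ and $\lra{N_0,Z}=\cV'$. Integration by parts gives
\begin{align*}
\dot\cP={}&-\cV'+\int\theta_x\big(\tfrac12\phi_t^2+\tfrac12g_x^2-\cN\big)-\int\theta_t\phi_tg_x\\
&+\dot Y\lra{\phi_t,Z_Y+\theta Z_x}-\lra{N_2,Z+\theta U_x}-\lra{g,\partial_YN_0}+\lra{\theta N_0,g_x}.
\end{align*}
The functions $Z_Y+\theta Z_x$ and $Z+\theta U_x$ are $O(e^{-Y/2})$ in $L^2$, because $\theta=\pm1$ within distance $Y/2$ of $\pm Y$. Since $e^{-Y}\lesssim\eps$, Lemma \ref{lemU} shows that the second line is $O(\eps^2e^{-Y/2})$. Moreover $\theta_x$ is supported in $\{|x|\le Y/2\}$, and
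\[
0\le\theta_x\lesssim1/Y,\qquad|\theta_t|\le|\dot Y|\theta_x .
\]
This proves \eqref{Pdot}.

The correction in $\tilde\cP$ is the usual virial term; compare \cite{KMMV}. Using $|\theta_{xxx}|\lesssim Y^{-3}$ and $|\theta_{xt}|\lesssim\eps Y^{-2}$, we find
\[
\frac d{dt}\int\theta_xg\phi_t=\int\theta_x(\phi_t^2-g_x^2-gN_1)+O\Big(\frac{\eps^2}{Y^3}+\frac{\eps^3}{Y^2}\Big).
\]
Therefore
\[
\frac{d\tilde\cP}{dt}=-\cV'+\int\theta_x\big(g_x^2+\tfrac12gN_1-\cN\big)-\int\theta_t\phi_tg_x+O\Big(\frac{\eps^2}{Y^3}+\frac{\eps^3}{Y^2}\Big).
\]
The quadratic terms in $\frac12gN_1-\cN$ cancel, and $W'''(2\pi)=0$. So on the support of $\theta_x$,
\[
|\tfrac12gN_1-\cN|\lesssim e^{-Y/2}|g|^3+g^4 .
\]
Finally, $|\theta_t\phi_tg_x|\le\theta_x(g_x^2+\dot Y^2\phi_t^2)$ and $\eps^3Y^{-2}\le\eps^2Y^{-3}+\eps^4Y^{-1}$. This proves \eqref{mono}. \qed

\section{The radiated energy}\label{appB}

\subsection{Proof that $\cE(\Psi)=\kappa$}
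Let $Y^\eps(t)$ solve $\dot Y=\sqrt q$ with $Y^\eps(0)=0$, and put $u=\partial_\eps U(Y^\eps(t))|_{\eps=0}$. In the rest of this subsection, $\sinh Y=t$. Differentiating $U_{tt}-U_{xx}+W'(U)=-\rho$ in $\eps$ gives
\begin{equation}\label{ueq}
u_{tt}+L_Yu+V'(f)=-\rho_1(Y).
\end{equation}
From $t=\int_0^{Y^\eps}q^{-1/2}$ and the bounds in the proof of Lemma \ref{lemU}, we get $\partial_\eps Y^\eps=O(1)$. Hence $u$, $u_t$ and $V'(f)$ are $O(e^{-||x|-|Y||})$.

Let $b\in C_c^\infty(\R\setminus\{0\})$ be even, and put $\psi=\int b(k)e^{i(kx-\omega t)}dk$. We apply Lemma \ref{leme} to the wave packet $\chi$ with $\chi_{tt}=\psi$, extending all pairings bilinearly. Then $e=\int b(k)e_k\,dk$, where
\[
e_k=e^{i(kx-\omega t)}\Big(1+\frac{2}{\omega^2\Delta}\big(ik\sinh x\cosh x-\cosh^2x-i\omega t\big)\Big).
\]
By Lemma \ref{lemU}, $\ell_Y(0,\rho_1)=0$. So \eqref{Psi} and Proposition \ref{propT} c) give
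\[
\Omega\big(\Psi,(\psi,\psi_t)(0)\big)=\int\lra{\rho_1,e}\,dt=-\iint V'(f)\,e\,dx\,dt .
\]
In the last step we used \eqref{ueq}. There are no boundary terms, because $e$ decays rapidly on $\{|x|\le c|t|\}$.

We integrate first in $t$. The substitution $t=y\cosh x$, with $\xi=\omega\cosh x$, gives
\[
\int V'(f)e_k\,dt=e^{ikx}\Big\{\cosh x\,(B-B'')+\frac2{\omega^2}\big[(ik\sinh x-\cosh x)B+\omega B'\big]\Big\}.
\]
The function $B$ and its derivatives decay rapidly as $\xi\to\infty$, so we may exchange the integrals in $x$ and $k$. After an integration by parts in the term $ike^{ikx}\sinh x\,B$, the integral in $x$ equals $\cR(k)$.

Write $\Psi=(\Psi_0,\Psi_1)$. We have shown that $\hat\Psi_1+i\omega\hat\Psi_0=-\cR$. Both Fourier transforms are real, since $\Psi$ is real and even. By Plancherel's theorem,
\[
\cE(\Psi)=\frac1{4\pi}\int\big(\hat\Psi_1^2+\omega^2\hat\Psi_0^2\big)\,dk=\kappa .
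\]

\subsection{Proof of part (e) of Theorem \ref{main}}
The constant $\nu_c$ is unchanged when $V$ is replaced by $-V$. For $V=(1-\cos\phi)^2$ we have $V'(4\arctan y)=64y^3(1-y^2)(1+y^2)^{-4}$. The residue theorem gives, for $\xi>0$,
\[
B(\xi)=\frac{i\pi}3(\xi^4-6\xi^3+3\xi^2+3\xi)e^{-\xi}.
\]
The expression in braces in \eqref{R} is then $\frac{i\pi}3e^{-\xi}$ times
\begin{equation}\label{poly}
\omega^2(4\xi^4-8\xi^3-36\xi^2+12\xi+12)+2\xi^6-24\xi^5+66\xi^4-18\xi^3-18\xi^2 .
\end{equation}
Put $I_n=\int e^{ikx}\xi^ne^{-\xi}dx$. The identity $\int e^{ikx}(\partial_x^2+k^2)(\xi^ne^{-\xi})\,dx=0$ reads
\[
I_{n+2}=(2n+1)I_{n+1}-(n^2-1)I_n-\omega^2\big(2nI_{n-1}-n(n-1)I_{n-2}\big).
\]
It gives
\begin{align*}
I_2&=I_1+I_0,& I_3&=3I_1+(3-2\omega^2)I_0,\\
I_4&=(12-4\omega^2)I_1+(12-8\omega^2)I_0,& I_5&=(60-28\omega^2)I_1+(60-46\omega^2)I_0,
\end{align*}
and $I_6=(360-204\omega^2)I_1+(360-306\omega^2+16\omega^4)I_0$. Inserting these into \eqref{poly}, we obtain $16\omega^4(I_0-I_1)$. Thus
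\[
\cR(k)=\frac{16\pi i}3\,\omega\int_\R\cos(kx)\,(1-\omega\cosh x)\,e^{-\omega\cosh x}\,dx .
\]
This gives the formula for $\nu_c^2$. At $k=0$ the integrand is negative for $x\ne0$, so $\cR(0)\ne0$.

For general $V$, the function $\cR$ is continuous in $k$, and $V\mapsto\cR(0)$ is a continuous linear functional. We have just seen that this functional is not zero. Outside its kernel we have $\kappa>0$. \qed

\begin{thebibliography}{99}
\bibitem{AMP} M. A. Alejo, C. Mu\~noz, J. M. Palacios, \emph{On the asymptotic stability of the sine-Gordon kink in the energy space}, arXiv:2003.09358.
\bibitem{BMW} B. Birnir, H. P. McKean, A. Weinstein, \emph{The rigidity of sine-Gordon breathers}, Comm. Pure Appl. Math. 47 (1994).
\bibitem{CPS} D. K. Campbell, M. Peyrard, P. Sodano, \emph{Kink-antikink interactions in the double sine-Gordon equation}, Physica D 19 (1986).
\bibitem{CSW} D. K. Campbell, J. F. Schonfeld, C. A. Wingate, \emph{Resonance structure in kink-antikink interactions in $\phi^4$ theory}, Physica D 9 (1983).
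\bibitem{CJ} G. Chen, J. Jendrej, \emph{Kink networks for scalar fields in dimension $1+1$}, Nonlinear Anal. 215 (2022).
\bibitem{CLL} G. Chen, J. Liu, B. Lu, \emph{Long-time asymptotics and stability for the sine-Gordon equation}, arXiv:2009.04260.
\bibitem{CL} G. Chen, J. L\"uhrmann, \emph{Asymptotic stability of the sine-Gordon kink}, arXiv:2411.07004.
\bibitem{De} J. Denzler, \emph{Nonpersistence of breather families for the perturbed sine Gordon equation}, Comm. Math. Phys. 158 (1993).
\bibitem{GGS} O. M. L. Gomide, M. Guardia, T. M. Seara, \emph{Critical velocity in kink-defect interaction models: rigorous results}, J. Differential Equations 269 (2020).
\bibitem{GH} R. H. Goodman, R. Haberman, \emph{Kink-antikink collisions in the $\phi^4$ equation: the $n$-bounce resonance and the separatrix map}, SIAM J. Appl. Dyn. Syst. 4 (2005).
\bibitem{HW} A. Hoffman, C. E. Wayne, \emph{Orbital stability of localized structures via B\"acklund transformations}, Differential Integral Equations 26 (2013).
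\bibitem{JKL} J. Jendrej, M. Kowalczyk, A. Lawrie, \emph{Dynamics of strongly interacting kink-antikink pairs for scalar fields on a line}, Duke Math. J. 171 (2022).
\bibitem{JL} J. Jendrej, A. Lawrie, \emph{Dynamics of kink clusters for scalar fields in dimension $1+1$}, preprint (2023).
\bibitem{KM} Yu. S. Kivshar, B. A. Malomed, \emph{Dynamics of solitons in nearly integrable systems}, Rev. Mod. Phys. 61 (1989).
\bibitem{KY} H. Koch, D. Yu, \emph{Asymptotic stability of the sine-Gordon kinks under perturbations in weighted Sobolev norms}, arXiv:2308.07679.
\bibitem{KMMV} M. Kowalczyk, Y. Martel, C. Mu\~noz, H. Van Den Bosch, \emph{A sufficient condition for asymptotic stability of kinks in general $(1+1)$-scalar field models}, arXiv:2008.01276.
\bibitem{LS} J. L\"uhrmann, W. Schlag, \emph{Asymptotic stability of the sine-Gordon kink under odd perturbations}, arXiv:2106.09605.
\bibitem{Ma} B. A. Malomed, \emph{Inelastic interactions of solitons in nearly integrable systems I, II}, Physica D 15 (1985).
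\bibitem{MORW} N. S. Manton, K. Ole\'s, T. Roma\'nczukiewicz, A. Wereszczy\'nski, \emph{Kink moduli spaces: collective coordinates reconsidered}, Phys. Rev. D 103 (2021).
\bibitem{MM} Y. Martel, F. Merle, \emph{Description of two soliton collision for the quartic gKdV equation}, Ann. of Math. 174 (2011).
\bibitem{Mo} A. Moutinho, \emph{On the collision problem of two kinks in the $\phi^6$ model with low speed}, preprint (2022).
\bibitem{Mu} C. Mu\~noz, \emph{On the inelastic two-soliton collision for gKdV equations with general nonlinearity}, Int. Math. Res. Not. (2010).
\bibitem{MP} C. Mu\~noz, J. M. Palacios, \emph{Nonlinear stability of 2-solitons of the sine-Gordon equation in the energy space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 36 (2019).
\bibitem{Pe} G. Perelman, \emph{Two soliton collision for nonlinear Schr\"odinger equations in dimension 1}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 28 (2011).
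\bibitem{Su} T. Sugiyama, \emph{Kink-antikink collisions in the two-dimensional $\phi^4$ model}, Prog. Theor. Phys. 61 (1979).
\end{thebibliography}

\end{document}
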